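\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{remark}{Remark}[section]

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}_0}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\iip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ran}{Ran}

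\title{Sound Waves in Arbitrary Gibbs States of Hamiltonian Particle Systems with Weak Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Thermal fluctuations of the momentum in classical matter are expected to travel as sound. The usual derivation replaces the stress by a combination of the conserved fields. That step needs decay of correlations, and it is not expected to hold in a solid. We derive the wave equation without it. We consider Newtonian particles in $\R^d$, $d\ge2$, with a smooth superstable pair potential of finite range. They undergo random collisions which act on the velocities, conserve momentum and energy, and may have vanishing rate. For every activity, every temperature and every ergodic Gibbs state, the momentum fluctuation field converges in the Euler scaling to a Gaussian solution of the equations of linear elasticity. The elastic constants are given by a static formula and do not depend on the noise. The proof has two steps. First, we homogenize an auxiliary Gibbs sampler and use it to split the stress into a fast and a slow part. Second, we show that the time derivative of the slow part is a momentum field. In isotropic states satisfying a Poincar\'e inequality we recover the full linearized Euler system with the adiabatic speed of sound.
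\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The Euler equations are believed to describe a large system of Newtonian particles when space and time are rescaled by the same factor \cite{morrey,spohnbook}. In thermal equilibrium the conserved fields are constant on average, and the prediction concerns their fluctuations, which should obey the linearized equations \cite[Part I, Chapter 7]{spohnbook}. This is the microscopic theory of sound. At fixed positive density the deterministic problem is open, apart from special models; see \cite{ps} for a recent account. A standard way of supplying the missing ergodicity is to add a weak noise that exchanges momentum between particles and leaves no trace in the limit.

With such a noise, Olla, Varadhan and Yau \cite{ovy} proved the law of large numbers for smooth solutions in a one-phase region, with a kinetic energy modified to bound the velocities; see also \cite{lo,flo}. Their entropy estimate does not resolve fluctuations. Linearized Euler equations for the fluctuations have been obtained for hard rods \cite{spohnrods}, for stochastic lattice gases \cite{bem}, and for hard spheres in a limit of vanishing density \cite{bgss}. Doyon \cite{doyon} proved an abstract version for one-dimensional systems with clustering, in terms of a space of conserved charges that is not identified. The closest result to ours is that of Olla and Xu \cite{ox} for a one-dimensional anharmonic chain. Their Gibbs measure is a product measure and their noise also moves the positions. They point out that a noise acting on the velocities alone presents an open problem, already for the chain. Continuum diffusions with one conservation law were treated at low density in \cite{spohnbrown,ot}. In this work we treat continuum particles in dimension $d\ge2$, with noise on the velocities alone and with no restriction on the density, the temperature or the phase. We know of no earlier result of this kind.

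The particles have unit mass, positions $q_i\in\R^d$, momenta $p_i\in\R^d$ and formal Hamiltonian
\begin{equation}
H=\frac12\sum_i|p_i|^2+\sum_{i<j}V(q_{ij}),\qquad q_{ij}=q_i-q_j .
\end{equation}
They start from an ergodic Gibbs state of density $\rho$ and inverse temperature $\beta$. We will show that the field $\ep^{d/2}\sum_ip_i(t/\ep)\,\delta_{\ep q_i(t/\ep)}$ converges to a stationary Gaussian solution of
\begin{equation}\label{eq:wave}
\rho\,\partial_t^2P=\Div(\mathsf C\,\nabla P),
\end{equation}
where the tensor $\mathsf C$ depends only on the state. In a fluid, \eqref{eq:wave} should carry only longitudinal waves. In a crystal it should carry shear waves as well, and in other ordered phases the number of modes depends on the broken symmetries \cite{mpp,wf}. Our formula for $\mathsf C$ is the same in all cases. It is an adiabatic counterpart of the stress fluctuation formula of Squire, Holt and Hoover \cite{shh}.

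The usual route to such a limit is the Boltzmann--Gibbs principle \cite{br}, by which each current may be replaced with its projection on the conserved fields. In a solid the strain is an additional slow variable. For a general Gibbs state the list of slow variables is unknown, and there is no spectral gap, decay of correlations or static central limit theorem to work with. We therefore do not try to find the list. We define the slow part of the stress by averaging it along a Gibbs sampler for a time of order $\ep^{-2}$. The gradient of this average solves a linear equation with a nonnegative operator of finite range. This operator comes from a Bochner identity of the kind used for spectral gaps in \cite{bcdp}, and it plays the role of the Helffer--Sj\"ostrand operator \cite{hs}. Naddaf and Spencer \cite{ns} homogenized the latter for convex gradient fields. We show that nonnegativity alone is enough to give the gradient a strong two-scale limit. The ergodic theorem and the noise then turn the time derivative of the slow stress into a momentum field, and the equations close.

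There are two further difficulties. The sampler controls conditional variances, whereas the Hamiltonian flow requires derivatives. We pass from one to the other by a local smoothing, whose constants grow with the number of nearby particles. These unbounded constants are absorbed by averaging momenta over mesoscopic boxes. Also, the slow stress is not known in advance to be Gaussian. We deduce this from the wave equation itself.

The paper is organized as follows. Section \ref{sec:results} defines the dynamics and states the results. Section \ref{sec:sampler} is static, and constructs the slow variables. Section \ref{sec:wave} derives \eqref{eq:wave}, and Section \ref{sec:fluid} identifies the limit in a fluid. Section \ref{sec:conclusion} concludes. The local estimates are proved in the Appendix.

\begin{remark}
The noise is needed throughout, and we prove nothing for the deterministic flow. The potential is bounded, and the collision rate between two particles has a polynomial tail, of arbitrarily high order, in their distance.
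\end{remark}

\section{Main Results}\label{sec:results}

We first describe the states and the dynamics. The first theorem is the convergence to \eqref{eq:wave} in every state. The second gives the complete linearized Euler system in a fluid.

We write $\Box_x=x+[0,1)^d$, and $n(\Lambda)$ for the number of particles in $\Lambda$. The gradient in $q_i$ is $\nabla_i$. A function is \emph{local} if it depends only on the particles in a bounded set, and $\tau_xf$ is the translate of $f$ by $x$. The symbols $\|\cdot\|$ and $\ip\cdot\cdot$ refer to the relevant $L^2$ space. Test functions, scalar or vector valued, belong to the space $\cS$ of real Schwartz functions whose unitary Fourier transform has compact support. We set $\psi_\ep(x)=\ep^{d/2}\psi(\ep x)$.

\subsection{States and dynamics.}

Let $d\ge2$. The potential $V\in C_c^\infty(\R^d)$ is even and superstable: for some $c_1,c_2>0$ and all finite configurations,
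\[
\sum_{i<j}V(q_{ij})\ge\sum_{x\in\Z^d}\big(c_1n(\Box_x)^2-c_2n(\Box_x)\big).
\]
It may have an attractive part. Fix any $z,\beta>0$. A \emph{state} is a grand canonical Gibbs measure $\mu$ on position configurations $q$, with parameters $(V,z,\beta)$, that is invariant and ergodic under the translations of $\R^d$ and satisfies Ruelle's bound. The bound says that the $n$-point correlation function is at most $z_*^n$ for some constant $z_*$. By \cite{ruelle}, translation invariant tempered Gibbs measures exist for all $z,\beta$, and each is a mixture of states. Ruelle's bound gives all exponential moments of local particle numbers, which we use without comment. Let $\rho$ be the density and $\rho_2(r)$ the two-point correlation function. Attaching independent $N(0,\beta^{-1}I)$ momenta gives the equilibrium measure $\nu$.

Let $A$ be the Liouville operator of $H$. In addition to the Hamiltonian motion, each pair $i,j$ collides at rate $\gamma g(q_{ij})$. In a collision a unit vector $\omega$ is drawn uniformly, and
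\begin{equation}\label{eq:collision}
p_i\to p_i-\big((p_i-p_j)\cdot\omega\big)\omega,\qquad p_j\to p_j+\big((p_i-p_j)\cdot\omega\big)\omega .
\end{equation}
We assume that $g$ is even, continuous and bounded, and that for some $c,\alpha>0$ and $\theta\in(0,1]$,
\begin{equation}\label{eq:noise}
\int|r|^2g(r)\,dr<\infty,\qquad g(r)\ge c(1+|r|)^{-\alpha},\qquad \ep^{1-\theta}\le\gamma=\gamma_\ep\le1 .
\end{equation}
Thus a particle need only collide about $\ep^{-\theta}$ times during the observation time $\ep^{-1}$, with $\theta$ as small as we like.

We approach the infinite system through partial dynamics, as in \cite{flo}. Let $\zeta_L(x)=\zeta(|x|-L)$, where $\zeta$ is smooth, nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Between collisions,
\[
\dot q_i=\zeta_L(q_i)p_i,\qquad \dot p_i=-\zeta_L(q_i)\sum_{j\ne i}\nabla V(q_{ij})+\beta^{-1}\nabla\zeta_L(q_i),
\]
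and the collision rates are multiplied by $\zeta_L(q_i)\zeta_L(q_j)$. Inside the ball of radius $L$ this is the original dynamics. Only finitely many particles move. The vector field multiplied by $e^{-\beta H}$ is divergence free, so $\nu$ is invariant. We always start from $\nu$, and we let $L\to\infty$ before $\ep\to0$. Precisely, an error tends to zero if $\lim_{\ep\to0}\limsup_{L\to\infty}$ of its absolute value vanishes.

\subsection{Convergence of the momentum field to elastic waves.}

Define the fields
\begin{gather*}
N_\ep(\psi)=\sum_i\psi_\ep(q_i),\qquad P_\ep(\phi)=\sum_i\phi_\ep(q_i)\cdot p_i,\\
K_\ep(\psi)=\sum_i\psi_\ep(q_i)\Big(\frac{|p_i|^2}2-\frac d{2\beta}\Big),\qquad U_\ep(\psi)=\frac12\sum_{i\ne j}\psi_\ep(q_i)V(q_{ij}).
\end{gather*}
The energy field is $E_\ep=K_\ep+U_\ep+\frac d{2\beta}N_\ep$. An additional argument $t$ means evaluation at microscopic time $t/\ep$. Since $\|P_\ep(\phi)\|^2=\rho\beta^{-1}\|\phi\|^2$, the momentum field extends to all $\phi\in L^2$. Its rate of change under the Hamiltonian flow is
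\begin{equation}\label{eq:force}
\cF_\ep(\phi):=\ep^{-1}AP_\ep(\phi)=\sum_i(\nabla\phi)_\ep(q_i):(p_i\otimes p_i-\beta^{-1}I)-J_\ep(\phi),
\end{equation}
where
\[
J_\ep(\phi)=\ep^{-1}\sum_{i<j}\nabla V(q_{ij})\cdot\big(\phi_\ep(q_i)-\phi_\ep(q_j)\big)-\beta^{-1}N_\ep(\Div\phi).
\]

To guess the elastic constants, imagine a sudden small strain $X\in\R^{d\times d}$. The immediate response is the Born term
\[
\cC_0(X)=\frac\rho\beta(\tr X)^2+\frac12\int Xr\cdot\nabla^2V(r)Xr\;\rho_2(r)\,dr .
\]
Local rearrangements then release part of the stress, and the temperature changes because energy is conserved. These effects involve the virial $\sigma(X)$ and the potential energy $u$ through a static covariance $[\cdot,\cdot]$, which counts only the fluctuations that relax locally. All three are defined in \eqref{eq:bracket} and \eqref{eq:sigma}, in terms of $V$ and $\mu$. Let $c_0=\rho d/(2\beta^2)$ and
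\begin{equation}\label{eq:elastic}
\cC(X)=\cC_0(X)-\beta[\sigma(X),\sigma(X)]+\frac{\beta\,\Gamma(X)^2}{c_0+[u,u]},\qquad \Gamma(X)=\frac{\rho}{\beta^2}\tr X-[u,\sigma(X)].
\end{equation}
We will see that $[\sigma(X),\sigma(X)]$ is always finite. If $[u,u]=\infty$, the last term of $\cC$ is omitted. Define the symmetric matrix $\Omega^2(k)$, which is quadratic in $k$, by
\[
\rho\;\xi\cdot\Omega^2(k)\xi=\cC(\xi\otimes k),\qquad \xi,k\in\R^d .
\]
We also write $\Omega^2$ for the differential operator with this symbol. Equation \eqref{eq:wave} stands for $\partial_t^2P=-\Omega^2P$.

\begin{thm}\label{thm:1}
Let $\mu$ be any state, and assume \eqref{eq:noise}. Then $\Omega^2(k)\ge0$. The variables $P_\ep(t,\phi)$, $t\ge0$, $\phi\in L^2(\R^d;\R^d)$, converge in finite-dimensional distributions and in covariance to the centered Gaussian field with
\begin{equation}\label{eq:cov}
\E\big[P(t,\phi)P(s,\phi')\big]=\frac\rho\beta\int\overline{\hat\phi(k)}\cdot\cos\big((t-s)\Omega(k)\big)\hat\phi'(k)\,dk .
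\end{equation}
Moreover, for $\psi\in\cS$, with errors that tend to zero in $L^1$,
\begin{equation}\label{eq:NE}
\begin{aligned}
N_\ep(t,\psi)-N_\ep(0,\psi)&=\int_0^tP_\ep(s,\nabla\psi)\,ds+o(1),\\
E_\ep(t,\psi)-E_\ep(0,\psi)&=\int_0^tP_\ep(s,\rho^{-1}\mathsf h\nabla\psi)\,ds+o(1),
\end{aligned}
\end{equation}
where $\mathsf h=\frac{(d+2)\rho}{2\beta}I+\frac12\int\big(V(r)I-\nabla V(r)\otimes r\big)\rho_2(r)\,dr$ is the enthalpy tensor.
\end{thm}

Some speeds in \eqref{eq:cov} may vanish, as the shear speed does in a fluid. The following static conditions make them positive.

\begin{proposition}\label{prop:speed}
\begin{enumerate}
\item[(i)] If $\limsup_\ep\Var N_\ep(\psi)\le C_*\|\psi\|^2$ for all $\psi\in\cS$, then $\cC(\xi\otimes k)\ge\rho^2(k\cdot\xi)^2/(\beta C_*)$.
\item[(ii)] Let $m$ be the ergodic limit of $|\Lambda|^{-1}\sum_{q_j\in\Lambda}e^{ik_*\cdot q_j}$ along cubes, so that $|m|$ is constant. If the field $\ep\,\mathrm{Im}\big(\bar m\sum_j\psi_\ep(q_j)e^{ik_*\cdot q_j}\big)$ has variance asymptotically at most $C_*\int|\hat\psi|^2|k|^{-2}dk$ for all $\psi\in\cS$, then $\cC(\xi\otimes k)\ge|m|^4(k_*\cdot\xi)^2|k|^2/(\beta C_*)$.
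\end{enumerate}
\end{proposition}

\begin{remark}
The hypothesis of (i) is finite compressibility. The hypothesis of (ii), with $m\ne0$, is the behavior expected near a Bragg peak. If it holds for $d$ independent vectors $k_*$, then all $d$ polarizations propagate. We do not prove that crystalline states exist.
\end{remark}

\subsection{Convergence to the linearized Euler equations in a fluid.}

Suppose now that for some $C,R<\infty$ and all $F\in L^2(\mu)$,
\begin{equation}\label{eq:poincare}
\Var F\le C\int_{\R^d}\E\Var\big(F\,\big|\,\text{particles at distance more than $R$ from $x$}\big)\,dx .
\end{equation}

\begin{thm}\label{thm:2}
Assume \eqref{eq:noise}, \eqref{eq:poincare} and $\mathsf h=h_0I$. Then the covariance matrix of $(N_\ep(\psi),E_\ep(\psi))$ converges to $\|\psi\|^2\Sigma$, with $\Sigma$ invertible. Let $(a_1,a_2)^T=\beta^{-1}\Sigma^{-1}(\rho,h_0)^T$. For $\phi\in\cS$,
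\begin{equation}\label{eq:euler}
P_\ep(t,\phi)-P_\ep(0,\phi)=\int_0^t(a_1N_\ep+a_2E_\ep)(s,\Div\phi)\,ds+o(1)
\end{equation}
in $L^1$, and $\Omega^2(k)=c_s^2\,k\otimes k$ with $c_s^2=a_1+a_2h_0/\rho>0$.
\end{thm}

\begin{remark}
Equations \eqref{eq:NE} and \eqref{eq:euler} form the linearized Euler system. The numbers $a_1,a_2$ are the standard fluctuation expressions for the derivatives of the pressure in the density and in the energy density \cite{spohnbook}, so $c_s$ is the adiabatic speed of sound.
\end{remark}

\begin{remark}
The hypotheses hold, for example, if $V\ge0$ is radial with range at most $1$ and $(3^d-1)(1-e^{-z})<1$. A unit cell is then empty with conditional probability at least $e^{-z}$, which gives Dobrushin's uniqueness condition. By \cite[Theorem 2.1]{wu}, that condition bounds the variance by a constant times the sum of the single-cell conditional variances, uniformly in the volume. Isotropy follows from uniqueness.
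\end{remark}

\section{From the Gibbs sampler to slow variables}\label{sec:sampler}

In this section all functions depend on positions only. We split $J_\ep$ and $U_\ep$ into a sum of locally centered functions and a part whose gradient is of order $\ep$, and we find the limit of that gradient.

\subsection{Set-up.}\label{sec:setup}

If a lattice $\ell_0\Z^d$ does not act ergodically, then the translation group has a nonzero eigenvalue in the dual lattice. There are countably many eigenvalues, so this excludes only countably many $\ell_0$ (compare \cite{pughshub}). We can therefore choose the unit of length so that $\Z^d$ acts ergodically and $V$ vanishes outside the ball of radius $1/5$.

Fix an integer $b\ge5^d+2$ and let $B_x=x+[-b,b]^d$ for $x\in\Z^d$. Let $\E_\Lambda$ be the conditional expectation given $n(\Lambda)$ and the particles outside $\Lambda$. Put $Q_x=1-\E_{B_x}$. Write $x\sim y$ if $|x-y|_\infty\le2b+1$. The orthogonal projections $Q_x$ and $Q_y$ commute when $x\not\sim y$.

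The gradient of $F$ is $DF=(Q_xF)_{x\in\Z^d}$, regarded as an element of $\bigoplus_x\Ran Q_x$. Let $\cG=\sum_xQ_x$ be the self-adjoint operator of the closed form $\|DF\|^2$, with the maximal form domain. It describes a Gibbs sampler that conserves particles. For $\lambda>0$ set
\[
F^\lambda=\lambda(\lambda+\cG)^{-1}F .
\]
Define $\cG_x=\sum_{y\not\sim x}Q_y$ in the same way; it commutes with $Q_x$. On $\bigoplus_x\Ran Q_x$ let
\[
(Wv)_x=\cG_xv_x+\sum_{y\sim x}Q_xv_y .
\]
The second term is bounded and symmetric, so $W$ is self-adjoint.

\begin{lemma}\label{lem:bochner}
We have $W\ge0$. The map $D^*v=\sum_xv_x$ extends to the form domain of $W$, with $\|D^*v\|^2\le\ip v{Wv}$. If $\|DF\|<\infty$, then
\begin{equation}\label{eq:intertwine}
DF^\lambda=\lambda(\lambda+W)^{-1}DF,\qquad F-F^\lambda=D^*(\lambda+W)^{-1}DF .
\end{equation}
\end{lemma}

\begin{proof}
For $x\not\sim y$ we have $\ip{Q_yv_x}{Q_xv_y}=\ip{v_x}{v_y}$. Hence, for finitely supported $v$ in the form domain,
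\[
\ip v{Wv}=\Big\|\sum_xv_x\Big\|^2+\frac12\sum_{x\not\sim y}\|Q_yv_x-Q_xv_y\|^2 .
\]
Such $v$ form a core for the form, which proves the first two claims. Let $G=(\lambda+\cG)^{-1}F$. Testing its equation against functions in $\Ran Q_x$ gives
\[
(\lambda+\cG_x)Q_xG+\sum_{y\sim x}Q_xQ_yG=Q_xF .
\]
Thus $(\lambda+W)DG=DF$. Finally $F^\lambda=\lambda G$ and $F-F^\lambda=D^*DG$.
\end{proof}

Let $\hh$ be the complexification of $\Ran Q_0$. The Fourier transform of $x\mapsto\tau_{-x}v_x$ decomposes $W$ into the operators
\[
W(\kappa)=\cG_0+\sum_{y\sim0}e^{i\kappa\cdot y}Q_0\tau_y\qquad\text{on }\hh .
\]
They are nonnegative for almost every $\kappa$, and by continuity for every $\kappa\in\R^d$. For compactly supported $w\in L^2(\R^d;\hh)$ put
\[
(I_\ep w)_x=\Big(\frac\ep{2\pi}\Big)^{d/2}\int e^{i\ep k\cdot x}\tau_xw(k)\,dk .
\]
On functions supported in a fixed ball, $I_\ep$ is an isometry for small $\ep$, and it carries multiplication by $W(\ep k)$ into $W$. For $f\in\hh$ we have $I_\ep(\hat\psi f)=(\psi_\ep(x)\tau_xf)_x$. For any function $f$ we write
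\[
Y_\ep(f,\psi)=\sum_{x\in\Z^d}\psi_\ep(x)(\tau_xf-\E f).
\]
The covariance in \eqref{eq:elastic} is
\begin{equation}\label{eq:bracket}
[f,f']=\lim_{\lambda\downarrow0}\,[f,f']_\lambda,\qquad [f,f']_\lambda=\ip f{(\lambda+W(0))^{-1}f'} .
\end{equation}
Here $[f,f]$ is finite exactly when $f\in\Ran W(0)^{1/2}$, and the limit exists for any two such vectors.

\begin{lemma}\label{lem:local}
Suppose $DF_\ep=I_\ep w_\ep$, where the $w_\ep$ have a common compact support and converge in $L^2$ to a finite sum $\sum_j\hat\psi_jf_j$, with $\psi_j\in\cS$ and $f_j\in\hh$. For $\lambda,\delta>0$ there are local $\chi_j\in\hh$, depending only on $f_j,\lambda,\delta$, with $\|\chi_j-(\lambda+W(0))^{-1}f_j\|\le\delta$ and
\[
\limsup_{\ep\to0}\Big\|F_\ep-F_\ep^\lambda-\sum_jY_\ep(\chi_j,\psi_j)\Big\|\le\delta\sum_j\|\psi_j\| .
\]
\end{lemma}

\begin{proof}
As $\kappa\to0$, the resolvent $(\lambda+W(\kappa))^{-1}$ converges in norm as a map from $\hh$ to the form domain. By Lemma \ref{lem:bochner}, the displayed norm tends to zero if $\chi_j$ is replaced by $\chi=(\lambda+W(0))^{-1}f_j$. It remains to approximate $\chi$ by local functions.

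Let $r=2b+2$. The projections $Q_y$, $y\in r\Z^d$, commute. For $f\in\hh$ and $x,y\in r\Z^d$ this gives $\ip{\tau_xf}{\tau_yf}=\ip{Q_y\tau_xf}{Q_x\tau_yf}$. Applying Cauchy--Schwarz on each coset of $r\Z^d$, we obtain
\begin{equation}\label{eq:fieldbound}
\|Y_\ep(f,\psi)\|^2\le C\|\psi\|^2\sum_{y\in r\Z^d}\|Q_yf\|^2 .
\end{equation}
Let $\Pi_n$ be the conditional expectation given the particles in $\{|x|_\infty\le nr+b+1\}$. Each $B_y$, $y\in r\Z^d$, either misses this cube or lies in it together with its unit neighborhood. So $Q_y$ preserves the range of $\Pi_n$ and commutes with $\Pi_n$. Hence $\Pi_n\chi\in\hh$, and $\sum_{y\in r\Z^d}\|Q_y(\chi-\Pi_n\chi)\|^2\to0$ by dominated convergence.
\end{proof}

\subsection{Long wavelengths.}

We now take $\lambda=M\ep^2$ with $M\ge1$. The next lemma is a corrector argument, in the spirit of the threshold analysis of periodic operators in \cite{bs}. We assume neither a gap above zero nor a kernel of finite dimension.

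\begin{lemma}\label{lem:homog}
Fix $k$ and write $W_\ep=W(\ep k)$. Let $w_\ep=W_0^{1/2}f+\ep g_\ep$, where $f\perp\ker W_0$ and $g_\ep\to g_0$ in $\hh$. There are a bounded operator $\bar W\ge0$ on $\ker W_0$ and a vector $y\in\ker W_0$ such that, for all $M\ge1$,
\begin{align}
\ep(M\ep^2+W_\ep)^{-1}w_\ep&\to(M+\bar W)^{-1}y\quad\text{in }\hh,\label{eq:h1}\\
\ip{w_\ep}{(M\ep^2+W_\ep)^{-1}w_\ep}&\to\|f\|^2+\ip y{(M+\bar W)^{-1}y}.\label{eq:h2}
\end{align}
Also $\|(M\ep^2+W_\ep)^{-1/2}w_\ep\|\le C(\|f\|+\|g_\ep\|)$, uniformly for $M\ge1$ and bounded $k$.
\end{lemma}

\begin{proof}
Expand $W_\ep=W_0+\ep W'+\ep^2W''+O(\ep^3)$, where $W'$, $W''$ and the remainder are bounded operators. Since $W_{2\ep}\ge0$,
\[
2W_\ep=W_0+W_{2\ep}+O(\ep^2)\ge W_0-C\ep^2 .
\]
For $R_\ep=(M+\ep^{-2}W_\ep)^{-1}$ this yields
\begin{equation}\label{eq:uniform}
\|R_\ep\|\le1,\qquad \|\ep^{-1}R_\ep^{1/2}W_0^{1/2}\|\le C .
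\end{equation}
The last assertion follows. It also follows that $R_\ep\to0$ strongly on $(\ker W_0)^\perp$.

Let $\Pi$ be the projection on $\ker W_0$, let $v\in\ker W_0$, and let $\chi$ be in the form domain. The form of $W_\ep$ at $v+\ep\chi$ is nonnegative for both signs of $\ep$. Therefore $\ip v{W'v}=0$ and
\[
\|W_0^{1/2}\chi\|^2+2\,\mathrm{Re}\ip\chi{W'v}+\ip v{W''v}\ge0 .
\]
By the Riesz theorem $W'v=W_0^{1/2}\mathsf Bv$, where $\mathsf B:\ker W_0\to(\ker W_0)^\perp$ is linear and $\|\mathsf Bv\|^2\le\ip v{W''v}$. In particular $\Pi W'\chi=\mathsf B^*W_0^{1/2}\chi$. Set $\bar W=\Pi W''-\mathsf B^*\mathsf B\ge0$ on $\ker W_0$.

Given $\delta>0$, choose $\chi$ in the domain of $W_0$ such that $e=W_0^{1/2}\chi+\mathsf Bv$ has norm at most $\delta$. Then
\[
(M+\ep^{-2}W_\ep)(v+\ep\chi)=\ep^{-1}W_0^{1/2}e+\big(Mv+W''v+W'\chi\big)+O(\ep).
\]
The projection of the term in parentheses on $\ker W_0$ is $(M+\bar W)v+\mathsf B^*e$. Applying $R_\ep$ and using \eqref{eq:uniform}, we get $\limsup_\ep\|v-R_\ep(M+\bar W)v\|\le C\delta$. Hence $R_\ep\to(M+\bar W)^{-1}\Pi$ strongly.

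Suppose first that $f=W_0^{1/2}\chi$ with $\chi$ in the domain of $W_0$. Then $w_\ep=(M\ep^2+W_\ep)\chi+\ep g'_\ep$ with $g'_\ep\to g_0-W'\chi$. The left sides of \eqref{eq:h1} and \eqref{eq:h2} equal
\[
\ep\chi+R_\ep g_\ep'\qquad\text{and}\qquad\ip\chi{(M\ep^2+W_\ep)\chi}+2\ep\,\mathrm{Re}\ip\chi{g'_\ep}+\ip{g'_\ep}{R_\ep g'_\ep}.
\]
Both limits follow, with $y=\Pi g_0-\mathsf B^*f$. Such $f$ are dense in $(\ker W_0)^\perp$, and \eqref{eq:uniform} extends the result to the general case.
\end{proof}

\subsection{Stress and energy.}

In the following sums we keep only the terms with a particle in $B_0$, since $Q_0$ annihilates the others. Define
\begin{equation}\label{eq:sigma}
\sigma(X)=Q_0\sum_{i<j}\nabla V(q_{ij})\cdot Xq_{ij},\qquad u=Q_0\sum_{i<j}V(q_{ij}),
\end{equation}
and
\begin{align*}
w_J(\kappa)&=Q_0\Big(\sum_{j<l}(e^{i\kappa\cdot q_j}-e^{i\kappa\cdot q_l})\nabla V(q_{jl})-\frac{i\kappa}\beta\sum_je^{i\kappa\cdot q_j}\Big),\\
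w_U(\kappa)&=\frac12\,Q_0\sum_{j\ne l}e^{i\kappa\cdot q_j}V(q_{jl}).
\end{align*}
These are smooth functions of $\kappa$, and $w_J(0)=0$. For $F_\ep=J_\ep(\phi)$, Fourier inversion gives $DF_\ep=I_\ep w_\ep$ with $w_\ep(k)=\ep^{-1}w_J(\ep k)\cdot\hat\phi(k)$. For $F_\ep=U_\ep(\psi)$ the same holds with $w_\ep(k)=w_U(\ep k)\hat\psi(k)$. In both cases $w_\ep$ is smooth in $(\ep,k)$. Since $Q_0n(B_0)=0$, its value at $\ep=0$ is the Fourier transform of
\[
f(x)=\sigma(\nabla\phi(x)),\qquad\text{respectively}\qquad f(x)=\psi(x)u .
\]
We call $f$ the \emph{profile} of $F_\ep$.

Integration by parts in the Gibbs measure gives
\begin{equation}\label{eq:ibp}
\ip{J_\ep(\phi)}{G}=\frac1{\beta\ep}\,\E\sum_i\phi_\ep(q_i)\cdot\nabla_iG .
\end{equation}
Take $G=J_\ep(\phi)$. The term containing $(\phi_\ep\cdot\nabla)\phi_\ep$ has mean zero by another integration by parts, and the other two terms give
\begin{equation}\label{eq:born}
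\|J_\ep(\phi)\|^2\to\beta^{-1}\int\cC_0(\nabla\phi)\,dx .
\end{equation}
By \eqref{eq:intertwine}, for fixed $\lambda$,
\begin{equation}\label{eq:iso}
\|J_\ep^\lambda(\phi)\|^2\le\ip{J_\ep(\phi)}{J_\ep^\lambda(\phi)}\to\int\Big(\beta^{-1}\cC_0(\nabla\phi)-[\sigma(\nabla\phi),\sigma(\nabla\phi)]_\lambda\Big)dx .
\end{equation}
Concentrating $\hat\phi$ near $\pm k$ shows that $\beta[\sigma(X),\sigma(X)]\le\cC_0(X)$ for $X=\xi\otimes k$. Such matrices span $\R^{d\times d}$. So $[\sigma(X),\sigma(X)]$ is finite for every $X$, and $\Omega^2(k)\ge0$.

We call $F_\ep^{[M]}:=F_\ep^{M\ep^2}$ the \emph{slow part} of $F_\ep$.

\begin{proposition}\label{prop:split}
Let $F_\ep,F'_\ep$ be fields of the form $J_\ep(\phi)$ or, if $[u,u]<\infty$, of the form $U_\ep(\psi)$. Let $f,f'$ be their profiles.
\begin{enumerate}
\item[(a)] For each $M\ge1$ there is a compactly supported $\eta\in L^2(\R^d;\hh)$ with $\|\ep^{-1}DF_\ep^{[M]}-I_\ep\eta\|\to0$. Also $\sum_x\|Q_xF_\ep^{[M]}\|=O(\ep^{-C})$ for some $C$.
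\item[(b)] $\lim_{M\to\infty}\lim_{\ep\to0}\ip{F'_\ep}{F_\ep-F_\ep^{[M]}}=\int[f'(x),f(x)]\,dx$. For test functions with Fourier support in a fixed ball, $\|F_\ep-F_\ep^{[M]}\|$ is bounded by a constant times the $L^2$ norm of the test function, uniformly in $M\ge1$ and small $\ep$.
\item[(c)] $\limsup_{\ep\to0}\|F_\ep^\lambda-F_\ep^{[M]}\|\to0$ as $\lambda\to0$ and $M\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
The vector $w_0(k)$ is a linear combination of finitely many fixed vectors in $\Ran W(0)^{1/2}$. Lemma \ref{lem:homog} therefore applies for each $k$, with bounds that permit dominated convergence in $k$.

By \eqref{eq:intertwine}, $\ep^{-1}DF_\ep^{[M]}$ is the image under $I_\ep$ of $M\ep(M\ep^2+W(\ep k))^{-1}w_\ep(k)$. So \eqref{eq:h1} proves the first part of (a). Each $k$-derivative of this compactly supported function is bounded by a power of $\ep^{-1}$. Integrating by parts gives $\|Q_xF_\ep^{[M]}\|\le C\ep^{-C}(1+|x|)^{-d-1}$, which is the second part.

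Next, $\ip{F'_\ep}{F_\ep-F_\ep^\lambda}=\ip{DF'_\ep}{(\lambda+W)^{-1}DF_\ep}$. Thus (b) follows from Lemma \ref{lem:homog}, polarization and $\|F-F^\lambda\|^2\le\ip F{F-F^\lambda}$. For $M\ep^2\le\lambda$ the spectral theorem gives
\[
\|F_\ep^\lambda-F_\ep^{[M]}\|^2\le\ip{F_\ep}{F_\ep-F_\ep^{[M]}}-\ip{F_\ep}{F_\ep-F_\ep^\lambda}.
\]
Both terms on the right tend to $\int[f,f]\,dx$, which proves (c).
\end{proof}

\subsection{Proof of Proposition \ref{prop:speed}}

The argument is a form of Mazur's inequality \cite{mazur}. If $\|DG_\ep\|\to0$, then $\ip{J_\ep(\phi)-J_\ep^\lambda(\phi)}{G_\ep}\to0$ by \eqref{eq:intertwine}. Using \eqref{eq:iso} and letting $\lambda\to0$, we get
\[
\limsup_\ep\ip{J_\ep(\phi)}{G_\ep}^2\le\beta^{-1}\int\cC(\nabla\phi)\,dx\;\limsup_\ep\Var G_\ep .
\]
Both fields in the proposition have $\|DG_\ep\|=O(\ep)$; note that moving finitely many particles does not change $m$. By \eqref{eq:ibp}, $\ip{J_\ep(\phi)}{G_\ep}$ tends to $\rho\beta^{-1}\int\phi\cdot\nabla\psi$ in case (i) and to $\beta^{-1}|m|^2\int\psi\,k_*\cdot\phi$ in case (ii). Take $\psi=\Div\phi$ and $\psi=-\Delta(k_*\cdot\phi)$ respectively, and concentrate $\hat\phi$ near $\pm k$. \qed

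\section{From the particle dynamics to the wave equation}\label{sec:wave}

In this section we show that the fast parts of the fields are equivalent to kinetic energy, and that the slow parts move with the momentum field. Together these two facts give a closed equation of second order.

\subsection{Set-up.}

Fix a time horizon $T$. For a family $F_\ep\in L^1(\nu)$ let
\[
\tn{F}=\limsup_{\ep\to0}\,\limsup_{L\to\infty}\,\sup_{t\le T}\E\Big|\int_0^tF_\ep(s)\,ds\Big| .
\]
We write $F\simeq F'$ if $\tn{F-F'}=0$. By stationarity, $\tn F\le T\limsup_\ep\E|F_\ep|$.

The generator is $A_L+\gamma S_L$, where $A_L$ generates the flow and $S_L$ the collisions. Let $\cD_L(G)=\ip G{-S_LG}$, and let $\cD\ge\cD_L$ be the same form without the cutoff. Let $\|F\|_{-1}$ be the best constant in $|\ip FG|\le\|F\|_{-1}\cD_L(G)^{1/2}$. The next lemma is the usual Kipnis--Varadhan estimate \cite{kv}.

\begin{lemma}\label{lem:kv}
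For $t\le T$ and $F\in L^2(\nu)$,
\begin{equation}\label{eq:kv}
\E\Big(\int_0^tF(s)\,ds\Big)^2\le CT\,\frac\ep\gamma\,\|F\|_{-1}^2 .
\end{equation}
If $F$ is also continuously differentiable in the moving particles, then
\begin{equation}\label{eq:dynkin}
\E\Big(F(t)-F(0)-\int_0^t\ep^{-1}A_LF(s)\,ds\Big)^2\le CT\,\frac\gamma\ep\,\cD(F).
\end{equation}
\end{lemma}

\begin{proof}
Given the frozen particles and the number of the others, $A_L$ is skew-adjoint and $S_L$ is bounded. Let $\lambda=\ep/T$ and $G=(\lambda-A_L-\gamma S_L)^{-1}F$. Then $\lambda\|G\|^2+\gamma\cD_L(G)=\ip FG$, so both terms on the left are at most $\|F\|_{-1}^2/\gamma$. By Dynkin's formula,
\[
\int_0^tF(s)\,ds=\ep G(0)-\ep G(t)+\lambda\int_0^tG(s)\,ds+\ep\,\mathcal M_t,
\]
where the martingale has $\E\mathcal M_t^2=2\gamma t\ep^{-1}\cD_L(G)$. This gives \eqref{eq:kv}. For \eqref{eq:dynkin}, apply Dynkin's formula to $F$, and use \eqref{eq:kv} with $\|S_LF\|_{-1}^2\le\cD_L(F)$.
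\end{proof}

Let $S^\Lambda$ generate collisions at rate one between all pairs in $\Lambda$. For disjoint cubes $\Lambda$ of side $\ell\ge1$ inside the ball of radius $L$, the lower bound on $g$ and Cauchy--Schwarz give
\begin{equation}\label{eq:boxes}
\Big\|\sum_\Lambda S^\Lambda G_\Lambda\Big\|_{-1}^2\le C\ell^\alpha\sum_\Lambda\ip{G_\Lambda}{-S^\Lambda G_\Lambda}.
\end{equation}
We use this for series over all cubes of a partition that converge absolutely in $L^1$. The cubes not contained in the ball then contribute nothing as $L\to\infty$.

The following two lemmas are proved in Appendix \ref{app:local}.

\begin{lemma}\label{lem:velocity}
Let $f\in L^2(\nu)$ be local, with $\E[f\,|\,q]=0$. Then $Y_\ep(f,\psi)\simeq P_\ep(a\psi)+a'K_\ep(\psi)$, where
\[
a=\frac\beta\rho\,\E\Big[f\sum_ip_i\Big],\qquad a'=\frac1{c_0}\,\E\Big[f\sum_i\frac{|p_i|^2}2\Big].
\]
The sums run over the particles in any bounded set that determines $f$.
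\end{lemma}

\begin{lemma}\label{lem:position}
Let $f\in L^2(\mu)$ be local, with $\E_\Lambda f=0$ for some cube $\Lambda$. Let $U_\Lambda$ be the potential energy of the pairs having a particle in $\Lambda$. Then $Y_\ep(f,\psi)\simeq c_0^{-1}\ip f{U_\Lambda}K_\ep(\psi)$.
\end{lemma}

Lemma \ref{lem:velocity} also applies when the test function is evaluated at the particles rather than at lattice points. Distant terms are orthogonal, so the difference is $O(\ep)$ in $L^2$.

\subsection{Fast parts.}

Define
\begin{equation}\label{eq:Z}
Z_\ep^M(\phi)=-J_\ep^{[M]}(\phi)+\frac{\Theta_\ep^M\big(\Gamma(\nabla\phi)\big)}{c_0+[u,u]},\qquad \Theta_\ep^M=K_\ep+U_\ep-U_\ep^{[M]} .
\end{equation}
The second term of $Z_\ep^M$ is omitted if $[u,u]=\infty$.

\begin{proposition}\label{prop:fast}
For $\phi\in\cS$, we have $\tn{\cF(\phi)-Z^M(\phi)}\to0$ as $M\to\infty$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:velocity}, applied to the first term of \eqref{eq:force}, gives
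\begin{equation}\label{eq:kinetic}
\cF_\ep(\phi)\simeq\frac{\rho}{\beta^2c_0}K_\ep(\Div\phi)-J_\ep(\phi).
\end{equation}
For fixed $\lambda$, Lemmas \ref{lem:local} and \ref{lem:position} give
\begin{equation}\label{eq:fast}
J_\ep(\phi)-J_\ep^\lambda(\phi)\simeq c_0^{-1}K_\ep\big([u,\sigma(\nabla\phi)]_\lambda\big),\qquad U_\ep(\psi)-U_\ep^\lambda(\psi)\simeq c_0^{-1}[u,u]_\lambda K_\ep(\psi).
\end{equation}
Suppose $[u,u]<\infty$. Let $\lambda\to0$ and use Proposition \ref{prop:split}(c). Up to errors whose seminorm vanishes as $M\to\infty$, the field $\cF_\ep(\phi)$ equals $-J_\ep^{[M]}(\phi)+c_0^{-1}K_\ep(\Gamma(\nabla\phi))$, and $\Theta_\ep^M$ equals $c_0^{-1}(c_0+[u,u])K_\ep$. This proves the claim.

Suppose $[u,u]=\infty$. Since $\limsup_\ep\|U_\ep(\psi)-U_\ep^\lambda(\psi)\|^2\le[u,u]_\lambda\|\psi\|^2$, the second relation in \eqref{eq:fast} gives $\tn{K(\psi)}\le Tc_0[u,u]_\lambda^{-1/2}\|\psi\|$. Hence $K_\ep(\psi)\simeq0$, and $\cF_\ep(\phi)\simeq-J_\ep^\lambda(\phi)$ for every $\lambda$. Proposition \ref{prop:split}(c) again finishes the proof.
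\end{proof}

\subsection{Slow parts.}

We say that a family $G_\ep\in L^2(\nu)$ \emph{has velocity} $\Phi\in L^2(\R^d;\R^d)$ if
\begin{gather}
\sup_{t\le T}\E\Big|G_\ep(t)-G_\ep(0)-\int_0^tP_\ep(s,\Phi)\,ds\Big|\to0,\label{eq:vel1}\\
\frac\rho\beta\ip{\phi'}\Phi=-\lim_{\ep\to0}\ip{\cF_\ep(\phi')}{G_\ep}\quad\text{for all }\phi'\in\cS .\label{eq:vel2}
\end{gather}
The conserved fields have velocities. Indeed $\ep^{-1}AN_\ep(\psi)=P_\ep(\nabla\psi)$, and
\begin{align*}
\ep^{-1}AE_\ep(\psi)={}&\frac12\sum_i(\nabla\psi)_\ep(q_i)\cdot p_i\Big(|p_i|^2+\sum_{j\ne i}V(q_{ij})\Big)\\
&-\frac1{2\ep}\sum_{i<j}\big(\psi_\ep(q_i)-\psi_\ep(q_j)\big)\nabla V(q_{ij})\cdot(p_i+p_j).
\end{align*}
This is odd in the momenta, and Lemma \ref{lem:velocity} replaces it by $P_\ep(\rho^{-1}\mathsf h\nabla\psi)$. Collisions conserve momentum and energy, and $g$ has a second moment. Hence $\cD(P_\ep(\phi))$ and $\cD(E_\ep(\psi))$ are $O(\ep^2)$. For each of these fields $A_LF\to AF$ in $L^1$. So \eqref{eq:dynkin} proves \eqref{eq:NE}, together with
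\begin{equation}\label{eq:momentum}
\sup_{t\le T}\E\Big|P_\ep(t,\phi)-P_\ep(0,\phi)-\int_0^t\cF_\ep(s,\phi)\,ds\Big|\to0 .
\end{equation}
For $N_\ep$ and $E_\ep$, relation \eqref{eq:vel2} follows from the antisymmetry of $A$.

The slow parts are not differentiable, so we smooth them first. The next two lemmas are proved in Appendix \ref{app:smooth}. Put $n_x=n(B_x)$.

\begin{lemma}\label{lem:smooth}
There is a Markov operator $\cT$ that preserves $\mu$, commutes with the translations of $\Z^d$, maps local functions to local functions, and has the following properties.
\begin{enumerate}
\item[(a)] $\|\cT G-G\|\le C\|DG\|$.
\item[(b)] For bounded $G$, the function $\cT G$ is continuously differentiable in any finite set of positions. If $q_i\in\Box_x$, then
\[
\nabla_i\cT G=\nabla_i\cT Q_xG,\qquad |\nabla_i\cT G|\le Cn_x\,\big(\cT(G^2)\big)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:good}
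Call a lattice cube $\Lambda$ of side $\ell$ good if $n(\Lambda)\ge c_3\ell^d$ and $\sum_{x\in\Lambda}n_x^4\le c_4\ell^d$. For suitable $c_3,c_4>0$, the probability that $\Lambda$ is not good decays faster than every power of $\ell$.
\end{lemma}

By the bound in Lemma \ref{lem:smooth}(b), $\nabla_i\cT$ extends to $L^2(\mu)$. When $\sum_x\|v_x\|<\infty$ we may therefore define
\[
\cA v=\sum_x\sum_{q_i\in\Box_x}p_i\cdot\nabla_i\cT v_x\in L^1(\nu).
\]
If $\sum_x\|Q_xG\|<\infty$, then
\begin{equation}\label{eq:chain}
\cT G(t)-\cT G(0)=\int_0^t\ep^{-1}\cA DG(s)\,ds+o_L(1),\qquad \ip{P_\ep(\phi')}{\ep^{-1}\cA DG}=\ip{J_\ep(\phi')}{\cT G}.
\end{equation}
Here $o_L(1)\to0$ in $L^1$ as $L\to\infty$, uniformly in $t\le T$. For bounded $G$ these are the chain rule and \eqref{eq:ibp}. The general case follows by truncating $G$, which does not increase any $\|Q_xG\|$.

The factors $n_x$ prevent a direct bound on $\cA v$ in terms of $\|v\|=(\sum_x\|v_x\|^2)^{1/2}$. After integration in time such a bound does hold.

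\begin{lemma}\label{lem:remainder}
If $\sum_x\|v_{\ep,x}\|=O(\ep^{-C'})$ for some $C'$, then $\tn{\cA v}\le CT\limsup_\ep\|v_\ep\|$.
\end{lemma}

\begin{proof}
We may assume that $\|v_\ep\|$ is bounded, and we drop the index $\ep$. For $q_i\in\Box_x$ let $y_i=\nabla_i\cT v_x$, and let $r_x=(\cT(v_x^2))^{1/2}$. Then $|y_i|\le Cn_xr_x$ and $\|r_x\|=\|v_x\|$. Partition space into cubes $\Lambda$ of side $\ell=\lfloor\ep^{-\theta/(2\alpha+2d)}\rfloor$. The cubes that are not good contribute at most
\[
C\sum_x\|v_x\|\;\|n_0^2\|_{L^4}\;\mu(\Lambda\text{ is not good})^{1/4}
\]
in $L^1$. This tends to zero by Lemma \ref{lem:good}.

In a good cube write $p_i=\bar p_\Lambda+(p_i-\bar p_\Lambda)$, where $\bar p_\Lambda$ is the average momentum. Given $q$, the averages are independent, with covariance $I/(\beta n(\Lambda))$. So their total contribution has second moment at most
\[
C\,\E\sum_{\Lambda\text{ good}}\frac1{n(\Lambda)}\Big(\sum_{x\in\Lambda}n_x^2r_x\Big)^2\le C\,\E\sum_{\Lambda\text{ good}}\frac{\sum_{x\in\Lambda}n_x^4}{n(\Lambda)}\sum_{x\in\Lambda}r_x^2\le C\|v\|^2 .
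\]
What remains is the sum of $F_\Lambda=\mathbf 1_{\{\Lambda\text{ good}\}}\sum_{q_i\in\Lambda}y_i\cdot(p_i-\bar p_\Lambda)$. Averaging \eqref{eq:collision} over $\omega$ shows that $S^\Lambda F_\Lambda=-d^{-1}n(\Lambda)F_\Lambda$. By \eqref{eq:boxes},
\[
\Big\|\sum_\Lambda F_\Lambda\Big\|_{-1}^2\le C\ell^\alpha\sum_\Lambda\|F_\Lambda\|^2\le C\ell^\alpha\,\E\sum_{\Lambda\text{ good}}\sum_{x\in\Lambda}n_x^3r_x^2\le C\ell^{\alpha+d}\|v\|^2 .
\]
Since $\ell^{\alpha+d}\ep/\gamma\le\ep^{\theta/2}$, this part is negligible by \eqref{eq:kv}.
\end{proof}

\begin{proposition}\label{prop:slow}
Each slow part $F_\ep^{[M]}$ in Proposition \ref{prop:split} has a velocity. Consequently $Z_\ep^M(\phi)$ has a velocity $\Phi_M$, and $\Phi_M\to-\Omega^2\phi$ in $L^2$ as $M\to\infty$.
\end{proposition}

\begin{proof}
Let $G_\ep=F_\ep^{[M]}$ and $\delta>0$. By Proposition \ref{prop:split}(a) there are finitely many $\psi_j\in\cS$ and real bounded local $\eta_j\in\hh$ such that
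\[
\ep^{-1}DG_\ep=\sum_jI_\ep(\hat\psi_j\eta_j)+v_\ep,\qquad\limsup_\ep\|v_\ep\|\le\delta .
\]
The family $v_\ep$ satisfies the hypothesis of Lemma \ref{lem:remainder}. Also $\cA I_\ep(\hat\psi_j\eta_j)=Y_\ep(f_j,\psi_j)$, where $f_j=\sum_{q_i\in\Box_0}p_i\cdot\nabla_i\cT\eta_j$ is local, square integrable and odd in the momenta. By Lemma \ref{lem:velocity},
\[
\sum_jY_\ep(f_j,\psi_j)\simeq P_\ep(\Phi^\delta),\qquad\text{where}\qquad\frac\rho\beta\ip{\phi'}{\Phi^\delta}=\lim_\ep\Big\langle P_\ep(\phi'),\sum_jY_\ep(f_j,\psi_j)\Big\rangle .
\]
For the remainder, $\tn{\cA v}\le CT\delta$, and Lemma \ref{lem:smooth}(b) gives
\[
\limsup_\ep|\ip{P_\ep(\phi')}{\cA v_\ep}|\le C\limsup_\ep\sum_x\sup_{\Box_x}|\phi'_\ep|\;\|v_{\ep,x}\|\le C\delta\|\phi'\| .
\]
Finally, $\|\cT G_\ep-G_\ep\|=O(\ep)$, and $\ip{J_\ep(\phi')}{G_\ep}=-\ip{\cF_\ep(\phi')}{G_\ep}$ because $G_\ep$ depends only on positions. By \eqref{eq:chain}, the function $\Phi^\delta$ satisfies \eqref{eq:vel1} and \eqref{eq:vel2} up to errors $CT\delta$ and $C\delta\|\phi'\|$. The second bound shows that $\Phi^\delta$ is Cauchy in $L^2$ as $\delta\to0$. Its limit is a velocity of $G_\ep$.

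Since $\Theta_\ep^M=E_\ep-\frac d{2\beta}N_\ep-U_\ep^{[M]}$, the field $Z_\ep^M(\phi)$ has a velocity $\Phi_M$. To compute it, put $\psi=\Gamma(\nabla\phi)/(c_0+[u,u])$, or $\psi=0$ if $[u,u]=\infty$. Then
\begin{align*}
\ip{\cF_\ep(\phi')}{Z_\ep^M(\phi)}={}&\ip{J_\ep(\phi')}{J_\ep(\phi)}-\ip{J_\ep(\phi')}{J_\ep(\phi)-J_\ep^{[M]}(\phi)}\\
&+\frac\rho{\beta^2}\int\psi\Div\phi'\,dx-\ip{J_\ep(\phi')}{U_\ep(\psi)-U_\ep^{[M]}(\psi)} .
\end{align*}
As $\ep\to0$, every term vanishes if $\hat\phi$ and $\hat\phi'$ have disjoint supports. So $\hat\Phi_M$ is supported in the support of $\hat\phi$. We have $\limsup_\ep\|\cF_\ep(\phi')\|\le C\|\nabla\phi'\|$, and Proposition \ref{prop:split}(c) shows that $\limsup_\ep\|Z_\ep^M(\phi)-Z_\ep^{M'}(\phi)\|\to0$ as $M,M'\to\infty$. By \eqref{eq:vel2}, $\Phi_M$ is therefore Cauchy in $L^2$. By \eqref{eq:born}, Proposition \ref{prop:split}(b) and \eqref{eq:elastic}, the display tends to $\rho\beta^{-1}\ip{\phi'}{\Omega^2\phi}$ as $\ep\to0$ and then $M\to\infty$. This identifies the limit of $\Phi_M$.
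\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

We have already proved $\Omega^2\ge0$ and \eqref{eq:NE}. In this proof $o(1)$ denotes a term whose $L^1$ norm vanishes, uniformly in $t\le T$, when $L\to\infty$, $\ep\to0$ and $M\to\infty$ in this order. By \eqref{eq:momentum} and Propositions \ref{prop:fast} and \ref{prop:slow}, for $\phi\in\cS$,
\[
P_\ep(t,\phi)=P_\ep(0,\phi)+tZ_\ep^M(0,\phi)-\int_0^t(t-s)P_\ep(s,\Omega^2\phi)\,ds+o(1).
\]
The operator $\Omega^2$ does not enlarge Fourier supports, and $\|\Omega^{2n}\phi\|\le C^n\|\phi\|$. Iterating the identity $n$ times leaves a remainder of size $O(C^nT^{2n}/(2n)!)$. On a fixed Fourier support, $\limsup_\ep\|Z_\ep^M(\phi)\|\le C\|\phi\|$ uniformly in $M$, by \eqref{eq:born} and Proposition \ref{prop:split}(b). We may therefore sum the series, and we obtain
\begin{equation}\label{eq:solution}
P_\ep(t,\phi)=P_\ep\big(0,\cos(t\Omega)\phi\big)+Z_\ep^M\Big(0,\frac{\sin(t\Omega)}\Omega\phi\Big)+o(1).
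\end{equation}
Both multipliers are entire functions of $\Omega^2$, so they preserve $\cS$.

It remains to find the joint law of the two initial fields. Given $q$, the fields $P_\ep$ and $K_\ep$ are uncorrelated sums of independent terms with uniformly small coefficients. Their conditional variances converge in probability by the ergodic theorem. By Lindeberg's theorem, their conditional law converges in probability to that of independent Gaussians with deterministic variances. Now $Z_\ep^M(\phi')$ is the sum of a function of $q$ and a field $K_\ep$. Hence
\begin{equation}\label{eq:indep}
\E\,e^{iP_\ep(\phi)+iZ_\ep^M(\phi')}=e^{-\rho\|\phi\|^2/2\beta}\;\E\,e^{iZ_\ep^M(\phi')}+o(1).
\end{equation}
Given $\phi'\in\cS$, choose $t>0$ so small that $t\|\Omega(k)\|<\pi$ on the support of $\hat\phi'$. Then $\phi'=\Omega^{-1}\sin(t\Omega)\phi$ for some $\phi\in\cS$. By stationarity, $P_\ep(t,\phi)$ has the law of $P_\ep(\phi)$. So \eqref{eq:solution} and \eqref{eq:indep} give
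\[
e^{-\rho\|\phi\|^2/2\beta}=e^{-\rho\|\cos(t\Omega)\phi\|^2/2\beta}\;\E\,e^{iZ_\ep^M(\phi')}+o(1).
\]
Since $\|\sin(t\Omega)\phi\|=\|\Omega\phi'\|$, this says that
\begin{equation}\label{eq:gauss}
\E\,e^{iZ_\ep^M(\phi')}=e^{-\rho\|\Omega\phi'\|^2/2\beta}+o(1).
\end{equation}
By \eqref{eq:solution}, \eqref{eq:indep} and \eqref{eq:gauss}, any finite sum $\sum_jP_\ep(t_j,\phi_j)$ converges in law to a centered Gaussian with variance
\[
\frac\rho\beta\Big\|\sum_j\cos(t_j\Omega)\phi_j\Big\|^2+\frac\rho\beta\Big\|\sum_j\sin(t_j\Omega)\phi_j\Big\|^2 .
\]
This is \eqref{eq:cov}. The fourth moments of $P_\ep(\phi)$ are bounded, so the covariances converge too. The extension from $\cS$ to $L^2$ follows from $\|P_\ep(\phi)\|^2=\rho\beta^{-1}\|\phi\|^2$. \qed

\section{From elastic waves to the linearized Euler equations}\label{sec:fluid}

In this section we assume \eqref{eq:poincare} and show that the density is the only slow variable that depends on positions. For repulsive potentials at low density, a statement of this type goes back to Spohn \cite{spohnbrown}.

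\subsection{The space of fluctuations.}

Let $1-\tilde Q_x$ be the conditional expectation given the particles outside $B_x$, with $n(B_x)$ left free. For large $b$, \eqref{eq:poincare} gives $\Var F\le C\sum_x\|\tilde Q_xF\|^2$. Section \ref{sec:setup} holds without change for the projections $\tilde Q_x$, and for this sampler $\|F^\lambda\|\le C\lambda\|F\|$ when $\E F=0$.

For local $f\in L^2(\mu)$, the field $Y_\ep(f,\psi)$ has bounded gradient and hence bounded variance. By Lemma \ref{lem:local} with small $\lambda$, it is asymptotically within $\delta\|\psi\|$ of $Y_\ep(f',\psi)$ for a local $f'\in\Ran\tilde Q_0$. Distant translates of such functions are orthogonal. Therefore
\[
\ip{Y_\ep(f_1,\psi_1)}{Y_\ep(f_2,\psi_2)}\to\iip{f_1}{f_2}\,\ip{\psi_1}{\psi_2}
\]
for a semi-inner product $\iip\cdot\cdot$ on local functions. Let $\cV$ be the resulting Hilbert space. The local functions in $\Ran\tilde Q_0$ are dense in $\cV$, and $\tau_xf=f$ in $\cV$.

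After centering, $N_\ep$, $U_\ep$ and $J_\ep$ differ from finite sums of fields $Y_\ep$ by functions whose gradient, and hence whose norm, is $O(\ep)$. Let $\mathbf n,\mathbf u\in\cV$ represent $N_\ep$ and $U_\ep$. Let $\cV_0$ be the closed span of the functions in Lemma \ref{lem:position}. For those functions, $\iip f{\mathbf n}=0$ and $\iip f{\mathbf u}=\ip f{U_\Lambda}$.

\begin{lemma}\label{lem:rank}
We have $\mathbf n\ne0$ and $\cV=\cV_0\oplus\R\mathbf n$.
\end{lemma}

\begin{proof}
For bounded local $h$ let
\[
f_{x,h}=z^{-1}\sum_{q_i\in\Box_x}h(q\setminus q_i)\exp\Big(\beta\sum_{j\ne i}V(q_{ij})\Big)-h(q).
\]
The Georgii--Nguyen--Zessin identity \cite{nz} states that
\[
\E\sum_iF(q_i,q\setminus q_i)=z\int\E\Big[F(y,q)\,e^{-\beta\sum_jV(y-q_j)}\Big]dy .
\]
It gives
\begin{equation}\label{eq:gnz}
\ip G{f_{x,h}}=\E\Big[h(q)\int_{\Box_x}\big(G(q\cup y)-G(q)\big)\,dy\Big].
\end{equation}
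Thus $f_{0,h}\in\Ran\tilde Q_0$, and $\iip{\mathbf n}{f_{0,1}}=1$, so that $\mathbf n\ne0$. Also $\E_\Lambda(f_{0,h}-f_{x,h})=0$ whenever $\Lambda$ contains both cells.

Modulo $\cV_0$ we therefore have $f_{0,\tau_xh}=f_{x,\tau_xh}=\tau_xf_{0,h}=f_{0,h}$. So we may replace $h$ by its average $\bar h$ over the translations in a cube of side $\ell$. By the ergodic theorem and dominated convergence, $\|f_{0,\bar h-\E h}\|\to0$. For $y\not\sim0$ we have $\|\tilde Q_yf_{0,\bar h-\E h}\|\le C\ell^{-d}$, and only $O(\ell^d)$ of these terms are nonzero. By \eqref{eq:fieldbound}, $f_{0,\bar h-\E h}\to0$ in $\cV$. Hence $f_{0,h}=(\E h)f_{0,1}$ modulo $\cV_0$.

Now fix a large cube $\Lambda'$ and work among the $L^2$ functions of the particles in $\Lambda'$. Suppose that $G\in\Ran\tilde Q_0$ is orthogonal to $\Ran Q_0$ and to all $f_{0,h}$. The first condition makes $G$ a function of $n(B_0)$ and of the particles outside $B_0$. By \eqref{eq:gnz}, the second makes it independent of $n(B_0)$. So $G=0$. It follows that $\cV_0+\R f_{0,1}$ is dense in $\cV$. Thus $\cV_0$ has codimension at most one, and $\mathbf n\perp\cV_0$ finishes the proof.
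\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

Adjoin to $\cV$ an orthogonal vector $\mathbf k$ of squared norm $c_0$, which represents $K_\ep$. The energy is represented by $\mathbf e=\mathbf k+\mathbf u+\frac d{2\beta}\mathbf n$. The matrix $\Sigma$ is the Gram matrix of $\mathbf n$ and $\mathbf e$, so it is invertible.

The vectors $f-c_0^{-1}\iip f{\mathbf u}\mathbf k$, $f\in\cV_0$, are orthogonal to $\mathbf n$ and $\mathbf e$. By Lemma \ref{lem:rank} they form a closed subspace of codimension two, which must be the whole orthogonal complement. By Lemma \ref{lem:position} and approximation, a field represented by such a vector is negligible. The difference of the two sides of \eqref{eq:kinetic} is negligible too, and it is orthogonal to $N_\ep$ and $E_\ep$. Hence $\cF_\ep(\phi)$ is equivalent to its limiting orthogonal projection on these two fields. By \eqref{eq:vel2},
\[
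\ip{\cF_\ep(\phi)}{N_\ep(\psi)}\to\frac\rho\beta\ip{\Div\phi}\psi,\qquad\ip{\cF_\ep(\phi)}{E_\ep(\psi)}\to\frac{h_0}\beta\ip{\Div\phi}\psi .
\]
So $\cF_\ep(\phi)\simeq(a_1N_\ep+a_2E_\ep)(\Div\phi)$, and \eqref{eq:momentum} gives \eqref{eq:euler}.

This last field has velocity $c_s^2\nabla\Div\phi$, where $c_s^2=(\beta\rho)^{-1}(\rho,h_0)\Sigma^{-1}(\rho,h_0)^T>0$. Using it in place of $Z_\ep^M(\phi)$ in the proof of Theorem \ref{thm:1} gives \eqref{eq:cov} with $c_s^2\,k\otimes k$ in place of $\Omega^2(k)$. The two limits must agree, so the two symbols are equal. \qed

\section{Conclusion}\label{sec:conclusion}

We have derived the equations of linear elasticity for the momentum fluctuations of a Hamiltonian particle system with weak collisional noise, in every ergodic Gibbs state. The slow variables of the state never had to be listed. A Gibbs sampler selects the one combination that drives the momentum, and the resulting elastic constants do not depend on the noise. Under a Poincar\'e inequality that combination is the linearized pressure.

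Several questions remain. The tail of $g$ is used only in \eqref{eq:boxes}. With collisions of finite range, momentum would have to be carried across empty regions by the motion itself, and Lemma \ref{lem:remainder} would need a new proof. It would also be natural to allow a singular core, for which the smoothing estimate has to be changed. Finally, we do not know whether \eqref{eq:elastic} agrees with the second derivative of a thermodynamic potential outside the setting of Theorem \ref{thm:2}.

\appendix

\section{Local replacement estimates}\label{app:local}

\subsection{Momenta.}

We prove Lemma \ref{lem:velocity}. Let $\mathsf m$ be the Maxwellian distribution. Given $q$, write the Hoeffding decomposition $f=\sum_If_I$. Here $I$ runs over nonempty sets of particles, and $f_I$ depends only on the momenta in $I$ and is centered in each of them. Define $h_f\in L^2(\mathsf m)$ by
\[
h_f(p)=\rho^{-1}\,\E\sum_if_{\{i\}}(q,p).
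\]
We first show that
\begin{equation}\label{eq:onebody}
Y_\ep(f,\psi)\simeq\sum_i\psi_\ep(q_i)h_f(p_i).
\end{equation}
Translates of $f$ with disjoint supports are orthogonal. So, for a fixed support, both sides are bounded in $L^2$ by $C\|f\|\|\psi\|$. We may therefore assume that $f$ is bounded and vanishes when its support contains more than $n_*$ particles.

Partition space into cubes $\Lambda$ of fixed integer side $\ell$, with corners $x_\Lambda$. Let $f_\Lambda$ be the sum of the $\tau_xf$ supported in $\Lambda$. By orthogonality,
\[
\limsup_\ep\Big\|Y_\ep(f,\psi)-\sum_\Lambda\psi_\ep(x_\Lambda)f_\Lambda\Big\|\le C\ell^{-1/2}.
\]
Let $\bar f_\Lambda$ be the average of $f_\Lambda$ over all permutations of the momenta in $\Lambda$. A transposition is a product of $d$ collisions with orthogonal directions $\omega$. Hence functions in the kernel of $S^\Lambda$ are symmetric, and $f_\Lambda-\bar f_\Lambda$ is orthogonal to that kernel. It is thus an $L^2$ limit of functions $S^\Lambda G$, with $G$ depending on $\Lambda$ only and vanishing for large $n(\Lambda)$. The field of $S^\Lambda G$ is negligible by \eqref{eq:kv} and \eqref{eq:boxes}, and the approximation errors in different cubes are orthogonal. So we may replace $f_\Lambda$ by $\bar f_\Lambda$.

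Let $n=n(\Lambda)$. For each $j\le n_*$, the function $f_\Lambda$ has at most $Cn$ nonzero components with $|I|=j$, and they are uniformly bounded. Symmetrization turns one of them into an average of $\binom nj$ orthogonal terms. For $j\ge2$ their total conditional norm is therefore at most $Cn\binom nj^{-1/2}\le C$. The components with $j=1$ become $\sum_{q_i\in\Lambda}h_\Lambda(p_i)$, where $h_\Lambda=n^{-1}\sum_i(f_\Lambda)_{\{i\}}$. The function $h_\Lambda$ is bounded, and by the ergodic theorem it converges to $h_f$ in $L^2(\mathsf m)$, in probability, as $\ell\to\infty$. Thus
\[
\Big\|\bar f_\Lambda-\sum_{q_i\in\Lambda}h_f(p_i)\Big\|^2=o(\ell^d).
\]
Since $\sum_\Lambda\psi_\ep(x_\Lambda)^2\to\ell^{-d}\|\psi\|^2$, letting $\ell\to\infty$ proves \eqref{eq:onebody}.

Next take $h\in L^2(\mathsf m)$ and $f=\mathbf 1_{\{n(\Box_0)=2\}}S^{\Box_0}\sum_{q_i\in\Box_0}h(p_i)$. Its field is negligible by \eqref{eq:kv} and \eqref{eq:boxes}. The corresponding $h_f$ is a positive multiple of
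\[
\mathcal Kh(p)=\iint\big(h(p')+h(p_*')-h(p)-h(p_*)\big)\,d\omega\,\mathsf m(dp_*),
\]
where primes denote momenta after the collision. The operator $\mathcal K$ is bounded and self-adjoint on $L^2(\mathsf m)$. Its kernel consists of the collision invariants, which for $d\ge2$ are spanned by $1$, $p$ and $|p|^2$ \cite{cip}. So $\sum_i\psi_\ep(q_i)h(p_i)\simeq0$ for every $h$ orthogonal to these functions. In \eqref{eq:onebody} we may then replace $h_f$ by its projection on them, which is $a\cdot p+a'(|p|^2/2-d/2\beta)$. \qed

\subsection{Positions.}

We prove Lemma \ref{lem:position}. Fix a cube $\Lambda'$ that contains the unit neighborhood of $\Lambda$, and consider functions $f$ of the positions in $\Lambda'$ with $\E_\Lambda f=0$. Distant translates are orthogonal, so $\|Y_\ep(f,\psi)\|\le C\|f\|\|\psi\|$. It is enough to treat a set of such $f$ with dense span.

Let $\mathsf X=(\mathsf X_i)$ be a vector field on configurations that moves only particles in the interior of $\Lambda$, and put
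\[
f=\sum_i\big(\beta\,\mathsf X_i\cdot\nabla_iU_\Lambda-\nabla_i\cdot\mathsf X_i\big).
\]
Given the exterior and $n(\Lambda)=n$, the positions in $\Lambda$ have a smooth positive density on the connected set $(\mathrm{int}\,\Lambda)^n$. A function on this set with zero weak gradient is constant. We therefore get a dense span from the fields $\mathsf X=h\,\mathsf X^0$. Here $\mathsf X^0$ is smooth and compactly supported in $(\mathrm{int}\,\Lambda)^n$ for one value of $n$, and $h$ is a bounded function of the particles in $\Lambda'\setminus\Lambda$.

By a further approximation we take for $h$ a smooth cylinder function multiplied by $\prod_j(1-\vartheta(q_j))$. The smooth function $\vartheta$ takes values in $[0,1]$, equals one near $\partial\Lambda$, and is supported in a thin neighborhood of $\partial\Lambda$. Then $\mathsf X$ is smooth in all positions, also when a particle crosses $\partial\Lambda$. Its derivatives are bounded by polynomials in $n(\Lambda')$.

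Let $G=\sum_ip_i\cdot\mathsf X_i$. The function $\ep Y_\ep(G,\psi)$ has norm $O(\ep)$ and Dirichlet form $O(\ep^2)$. By \eqref{eq:dynkin}, $Y_\ep(AG,\psi)\simeq0$. Now
\[
AG=-\beta^{-1}f+f',\qquad f'=\sum_{i,j}p_i\cdot(p_j\cdot\nabla_j)\mathsf X_i-\beta^{-1}\sum_i\nabla_i\cdot\mathsf X_i .
\]
The function $f'$ is even in the momenta and has conditional mean zero given $q$. A Gaussian computation and two integrations by parts give
\[
\E\Big[f'\sum_i\frac{|p_i|^2}2\Big]=\beta^{-2}\,\E\sum_i\nabla_i\cdot\mathsf X_i=\beta^{-1}\,\E\sum_i\mathsf X_i\cdot\nabla_iU_\Lambda=\beta^{-1}\ip f{U_\Lambda}.
\]
Lemma \ref{lem:velocity}, applied to $f'$, completes the proof. \qed

\section{Smoothing and density estimates}\label{app:smooth}

\subsection{The smoothing operator.}

We prove Lemma \ref{lem:smooth}. Let $\vartheta:\R^d\to[0,1]$ be smooth, equal to one near $[0,\frac15]^d$ and supported in $(-\frac15,\frac25)^d$. Let $a=\sin^2(\pi\vartheta/2)$, so that $|\nabla a|^2\le Ca(1-a)$. For $y\in\frac15\Z^d$ define a step $T_y$ as follows.

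Mark each particle independently with probability $a(q_i-y)$. Remove the marked particles and insert the same number of new ones. Their positions $x_j$ have density proportional to $\prod_ja(x_j-y)$ times their Boltzmann weight in the presence of the unmarked particles.

This resamples the marked particles from their conditional law, given their number and the unmarked particles. So $T_y$ is the compression to $L^2(\mu)$ of a conditional expectation. It preserves $\mu$, it is self-adjoint, and $0\le T_y\le1$. If $y\in\Box_x$, it fixes $\ker Q_x$, whence $1-T_y\le Q_x$.

Steps whose indices lie in the same coset of $\Z^d$ do not interact, and we perform them simultaneously. Their product $T'$ satisfies $0\le1-T'\le\sum_y(1-T_y)$, so that $\|G-T'G\|^2\le\|DG\|^2$. Let $\cT$ be the product of the $5^d$ operators $T'$ in a fixed order. Telescoping gives (a).

Each of the $5^d$ layers moves particles and information by at most one unit in the supremum norm. Suppose two configurations differ by moving one particle near $\Box_x$. Since $b\ge5^d+2$, their outputs can be coupled so that they agree outside $B_x$ and have equal numbers of particles in $B_x$. Hence $\nabla_i\cT\E_{B_x}G=0$ for $q_i\in\Box_x$, which is the identity in (b).

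Particle $i$ is certainly removed, at the latest in the step with $q_i\in y+[0,\frac15]^d$. Perform first the finitely many steps that can see $q_i$, together with the steps on which they depend. Record their marks and their new positions. Given this record, the final configuration $q'$ does not depend on $q_i$. The likelihood of the record is a smooth function of $q_i$, and the same holds jointly for finitely many particles. Therefore $\cT G$ is continuously differentiable, and
\[
\nabla_i\cT G(q)=\E\big[G(q')\,\Xi_i\,\big|\,q\big],
\]
where $\Xi_i$ is the logarithmic derivative of the likelihood. Records of likelihood zero do not contribute, since the likelihood is smooth and nonnegative.

The variable $\Xi_i$ is a sum of a bounded number of terms. A marking decision contributes a term with second moment at most $|\nabla a|^2/(a(1-a))\le C$. An insertion of $j$ particles contributes at most $2\beta j\|\nabla V\|_\infty$, and $j\le n_x$. Thus $\E[|\Xi_i|^2\,|\,q]\le Cn_x^2$, and Cauchy--Schwarz gives the bound in (b). \qed

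\subsection{Good cubes.}

We prove Lemma \ref{lem:good}. A cube of side $3$ is empty with conditional probability at most $(1+z)^{-1}$, whatever the configuration outside it. Indeed, a single particle in its central cell has no interaction. So $n(\Lambda)$ dominates a binomial variable with $\lfloor\ell/3\rfloor^d$ trials and success probability $z/(1+z)$. For small $c_3$, the first condition fails with exponentially small probability.

For the second condition, $\sum_{x\in\Lambda}n_x^4\le CS$, where $S=\sum_xn(\Box_x)^4$ is summed over a cube of side $\ell+2b$. Every power of $S$ is a nonnegative combination of products of falling factorials of the cell occupation numbers. By Ruelle's bound, $\E S^j$ is at most its value for a Poisson process of intensity $z_*$. For that process the terms of $S$ are independent, with $L^j$ norms at most $Cj^4$. The Marcinkiewicz--Zygmund inequality gives
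\[
\|S\|_{L^j}\le C\ell^d+Cj^{9/2}\ell^{d/2},\qquad j\ge2 .
\]
With $j=\lfloor\ell^{d/9}\rfloor$ this is at most $C_1\ell^d$. By Markov's inequality, $\mu(S>2C_1\ell^d)\le2^{-j}$. \qed

\end{document}
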